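# The road–field invasion front up to a bounded error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the level sets of the Fisher–KPP road–field model of Berestycki, Roquejoffre and Rossi up to a bounded error, uniformly in the direction, for every road diffusivity $D$. For $D>2$ the logarithmic delay exponent is $3/2$, $1/2$, $1$ or $2$, according to the direction. At the threshold $D=2$, the delay exponent of the leading edge depends continuously on the exchange rates.

## 1. Introduction and results

With the field diffusivity and growth rate normalised to $1$, and the road density rescaled, the model of [BRR1] is

$$
\begin{cases}
v_t=\Delta v+f(v), & x\in\mathbb R,\ y>0,\\
U_t=DU_{xx}+\mu\,(v|_{y=0}-U), & x\in\mathbb R,\\
-v_y=\nu\,(U-v), & y=0,
\end{cases}\tag{1.1}
$$

where $D,\mu,\nu>0$. We assume $f\in C^2[0,1]$, $f(0)=f(1)=0$, $f'(0)=1$ and $0<f(s)\le s$ on $(0,1)$. The initial data are continuous, compactly supported, $[0,1]$-valued and not both zero.

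**Previous results.** The speed along the road exceeds $2$ exactly when $D>2$ [BRR1]. Pauthier [P] showed that this threshold persists for nonlocal exchanges, and studied how the exchange terms affect the speed. The speed in every direction was found in [BRR2]. Henderson and Lam [HL] recovered it through a Hamilton–Jacobi equation and identified the optimal paths.

These results locate the front up to $o(t)$. Caffarelli and Roquejoffre [CR, §1.2] name the description of the level sets with $O(1)$ precision as the next step, and study a free boundary analogue.

Without a road, the front lags behind $2t$ by $\frac32\log t$ on the line [B, HNRR] and by $2\log t$ in the plane [G, RRR]. Logarithmic delays are also known in periodic media [S], and for a transport model of similar structure to (1.1) [FRZ]. To my knowledge none was known for (1.1), even along the road. We solve the $O(1)$ problem for all parameters and directions.

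**The limit shape.** For $p=(\alpha,\beta)\in[0,\infty)^2$ put
$$H=1+|p|^2,\qquad k=H-D\alpha^2+\frac{\mu\beta}{\nu+\beta}.$$
The function $k(\cos\theta,\sin\theta)$ increases on $[0,\pi/2]$. Let $\theta_c$ be its zero if $D>2$, and let $\theta_c=0$ otherwise. For $\theta\ge\theta_c$ set $p(\theta)=(\cos\theta,\sin\theta)$ and $\omega(\theta)=2p(\theta)$.

If $D>2$, the equation $k=0$ defines a curve $\beta=\beta(\alpha)$. Let $\Lambda(\alpha)$ be the value of $H$ on it, let $\alpha_*$ minimise $\Lambda(\alpha)/\alpha$, and let $\alpha_c=\cos\theta_c$. For $\alpha\in[\alpha_*,\alpha_c]$ put
$$\omega=\sigma\,(\Lambda',0)+2(1-\sigma)p,\qquad \sigma=\frac{1-|p|^2}{1-|p|^2+\alpha\Lambda'-\Lambda}.\tag{1.2}$$
The polar angle $\theta$ of $\omega$ increases from $0$ to $\theta_c$ (§2.1). This defines $p(\theta)$ and $\omega(\theta)$ on $[0,\theta_c]$.

Write $H(\theta)=H(p(\theta))$, $w(\theta)=|\omega(\theta)|$ and $w_*=w(0)$. The function $w$ is the directional speed of [BRR2].

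**The invasion time.** For $z=(x,y)$, let $\theta\in[0,\pi/2]$ be the angle between $z$ and the road. Put $r=2+|z|$, $\|z\|=|z|/w(\theta)$ and
$$b=\frac2\pi\arctan\frac{2\nu}{\mu}.$$
Define
$$
P(z)=\begin{cases}
(1+y)\,r^{-3}, & D<2,\\[2pt]
r^{-2}\min\{1+y,\ r/(1+y)\}^{b}, & D=2,\\[4pt]
\dfrac{1+y}{r^{2}}\cdot\dfrac{1+\sqrt r\,(\theta_c-\theta)_+}{\big(1+\sqrt r\,(\theta-\theta_c)_+\big)^2}, & D>2,
\end{cases}
$$
$$d(z)=-\frac{\log P(z)}{H(\theta)},\qquad \mathcal T(z)=\|z\|+d(z).$$
Let $F(t,z)$ denote $v(t,z)$ in the field and $U(t,x)$ on the road.

**Theorem.** *There are $C,c>0$ such that, for all $t\ge0$ and all $z$,*
$$F(t,z)\le Ce^{-c(\mathcal T(z)-t)}.\tag{1.3}$$
*Moreover $F(t,z)\to1$ uniformly as $t-\mathcal T(z)\to+\infty$. In particular, for each $m\in(0,1)$, $\ |t-\mathcal T(z)|$ is bounded on $\{F=m\}$.*

**Corollary.** *Fix $m\in(0,1)$.*

*(i) In a fixed direction $\theta$, the level set $\{v(t,\cdot)=m\}$ lies at distance*
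$$w(\theta)t-\kappa\,\frac{w(\theta)}{H(\theta)}\log t+O(1),$$
*with $\kappa$ given by the following table.*

| | $\theta=0$ | $0<\theta<\theta_c$ | $\theta=\theta_c>0$ | $\theta>\theta_c$ |
|---|---|---|---|---|
| $D<2$ | $3$ | – | – | $2$ |
| $D=2$ | $2$ | – | – | $2$ |
| $D>2$ | $3/2$ | $1/2$ | $1$ | $2$ |

*(ii) Let $(x_t,y_t)$ be a rightmost point of $\{v(t,\cdot)\ge m\}$. Then:*

- *for $D>2$, $\ x_t=w_*t-\frac{3}{2\alpha_*}\log t+O(1)$ and $y_t=O(1)$;*
- *for $D=2$, $\ x_t=2t-\big(2-\frac1\pi\arctan\frac{2\nu}\mu\big)\log t+O(1)$ and $y_t\asymp\sqrt t$;*
- *for $D<2$, $\ x_t=2t-\frac52\log t+O(1)$ and $y_t\asymp\sqrt t$.*

The boundedness of $y_t$ for $D>2$ was observed numerically by Coulon (see [CR]). We do not address $o(1)$ asymptotics or nonlocal exchange kernels.

**Method.** We use the Feynman–Kac formula with barriers, as in [B, G]. The main task is to estimate, uniformly in the direction, the probability that a road–field diffusion stays ahead of the front. We do this with approximately harmonic functions, in the spirit of [DW]. For $D=2$ the road acts as an oblique reflection, and the relevant function is the one used for wedges in [VW].

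All implicit constants are uniform in the direction. A quantity is *negligible* if it is $O(\exp(-T^c))$ for some $c>0$. By symmetry, target points have $x\ge0$.

## 2. Preliminaries

### 2.1 Geometry

Let $D>2$. The equation $k=0$ reads $(D-1)\alpha^2-1=\beta^2+\mu\beta/(\nu+\beta)$. The right side is concave and increasing in $\beta^2$, so $\Lambda''\ge2$. Differentiation gives
$$\Big(2\beta+\frac{\mu\nu}{(\nu+\beta)^2}\Big)\beta'=2(D-1)\alpha,\qquad\text{hence}\quad \alpha\beta'>\beta.\tag{2.1}$$
Thus $\alpha\Lambda'-\Lambda$ is increasing, negative near $(D-1)^{-1/2}$, and positive at $\alpha_c$. It follows that $\alpha_*<\alpha_c$ and $\beta(\alpha_*)>0$, and that $\sigma\asymp\alpha_c-\alpha$ and $1-\sigma\asymp\alpha-\alpha_*$.

From (1.2), $p\cdot\omega=\Lambda$ and $p'\cdot\omega=\Lambda'$. Therefore
$$p\cdot\omega'=0,\qquad p'\cdot\omega'=\sigma\Lambda''+2(1-\sigma)(1+\beta'^2)>0 .$$
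So $\omega'$ is nonzero and not parallel to $\omega$, and $\alpha\mapsto\theta$ is a diffeomorphism.

For every $D$, then, $p(\theta)$ is a Lipschitz normal to the arc $\omega$, and it turns monotonically by (2.1). Hence
$$0\le\|z\|-\frac{p(\theta')\cdot z}{H(\theta')}\lesssim r|\theta-\theta'|^2.\tag{2.2}$$
The first inequality also holds for $x<0$.

Each of $1+y$, $r$ and $1+\sqrt r(\theta-\theta_c)_\pm$ is at least $1$ and changes by $O(1+|z-z'|)$ between $z$ and $z'$. Since $H(\theta)$ is Lipschitz,
$$-C\le d(z)\lesssim\log r,\qquad |d(z)-d(z')|\lesssim\log(2+|z-z'|).\tag{2.3}$$

Once an angle $\theta'$ is chosen, we write $p=p(\theta')$, $H=H(\theta')$ and
$$S(t,z)=p\cdot z-Ht,\qquad j(t,z)=S(t,z)/H+d(z).$$
By (2.2), $j\le\mathcal T-t$ everywhere. If $|\theta-\theta'|\lesssim r^{-1/2}$, then
$$j=\mathcal T-t+O(1),\qquad Hj=S-\log P+O(1).\tag{2.4}$$

### 2.2 Tilted processes

Represent the road by an extra value $y=\star$, counted as height $0$ in formulas. The linearisation of (1.1) is symmetric for the measure $\mathfrak m=dx\otimes(dy+\frac\nu\mu\delta_\star)$. The function $F$ solves the linearised system with the additional absorption
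$$V=(1-f(v)/v)\mathbf 1_{y\ne\star},\qquad 0\le V\lesssim F.$$

A *tilt* is a vector $p$ together with a function $\psi>0$ such that
$$\psi''=\beta^2\psi,\qquad \psi'(0)+\nu(\psi(\star)-\psi(0))=0,\qquad k_\psi:=H-D\alpha^2+\mu\Big(1-\frac{\psi(0)}{\psi(\star)}\Big)\ge0 .$$
It defines a process $Y$ as follows.

- In $[0,\infty)$, $\ dY=\sqrt2\,dW+2(\psi'/\psi)\,ds+d\ell$, where $\ell$ is the reflection term at $0$.
- $Y$ jumps from $0$ to $\star$ at rate $\nu\psi(\star)/\psi(0)$ per unit of $\ell$.
- At $\star$, it returns to $0$ at rate $\mu\psi(0)/\psi(\star)$ and is killed at rate $k_\psi$.

With an independent standard Brownian motion $B$, set
$$q_s=2\int_0^s(\mathbf 1_{Y\ne\star}+D\mathbf 1_{Y=\star}),\qquad X_s=X_0\pm\alpha q_s+B(q_s),\qquad Z=(X,Y).$$
Throughout, the upper sign gives the *forward* process and the lower sign the *backward* process. Given $Y$, the variable $X_T$ is Gaussian with variance $\asymp T$.

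Conjugating the equation and applying Itô's formula shows that $u=e^{\alpha x-Ht}F/\psi$ satisfies
$$u(t,z)=\mathbb E_z\Big[u(t-\tau,Z_\tau)\,e^{-\int_0^\tau V(t-s,Z_s)ds}\Big]\tag{2.5}$$
for the backward process and stopping times $\tau\le t$. Killed paths contribute $0$.

By symmetry of the operator,
$$n_t=e^{\alpha x-Ht}\psi\,F(t,\cdot)\,\mathfrak m\tag{2.6}$$
is the distribution at time $t$ of the forward process started from $n_0$ and killed at the additional rate $V$. Its mass $|n_t|$ is nonincreasing.

We use two tilts.

- If $k\ge0$, the *decaying tilt* is $\psi=e^{-\beta y}$, $\psi(\star)=1+\beta/\nu$. It has $k_\psi=k$ and $u\asymp e^SF$.
- If $k,\beta>0$, the *growing tilt* is
$$\psi_p=e^{-\beta y}+\frac g\beta\sinh\beta y,\qquad \psi_p(\star)=\frac{\mu}{k+\frac{\mu\nu}{\nu+\beta}},\qquad g=\frac{(\nu+\beta)k}{k+\frac{\mu\nu}{\nu+\beta}}\asymp k .$$
It has $k_\psi=0$, bounded drift, and $\psi_p\lesssim(1+gy)e^{\beta y}$.

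For $p=p(\theta')$ with $\theta'>\theta_c$, we have $g\asymp1$ if $D<2$ and $g\asymp\theta'-\theta_c$ if $D\ge2$.

Finally, let $Z^0$ be the diffusion associated with (1.1) for $f=0$. Then $F(t-s,Z^0_s)$ is a supermartingale, so
$$F(t+s,z)\ge c_K\int_{|z'-z|\le K}F(t,z')\,\mathfrak m(dz')\qquad(1\le s\le K).\tag{2.7}$$

**Lemma 1.** *Let $T\ge1$.*

*(i) If $|p|\le2$, $k>0$ and $\beta\sqrt T\gtrsim1$, then $\sup_z (e^SF)(t+T,z)\lesssim\frac{\beta}{gT}|n_t|$, where $n_t$ refers to the growing tilt.*

*(ii) If $D\le2$, $p=(1,0)$ and $\psi=1$, then $Z_T$ has $\mathfrak m$-density $O(1/T)$.*

*Proof.* Let $G_T(y,y')$ be $\psi(y)/\psi(y')$ times the transition density of $Y$. This kernel is symmetric and does not depend on the choice of $\psi$. Put
$$\pi_l(s)=l(4\pi s^3)^{-1/2}e^{-\beta^2s-l^2/4s}.$$
Decomposing at the first and last visits to $0$ gives, for $y,y'\neq\star$,
$$G_T(y,y')=\frac12\int_{y-y'}^{y+y'}\pi_l(T)\,dl+\int_0^T\pi_{y+y'}(T-s)\,G_s(0,0)\,ds .$$

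Under the decaying tilt, $g$ is the killing rate per unit of $\ell$. So $\int_0^\infty G_s(0,0)\,ds=\mathbb E_0\ell_\infty=1/g$. By the spectral theorem $G_s(0,0)$ is then nonincreasing, hence at most $1/(gs)$.

Also $\int_0^\infty\pi_l=e^{-\beta l}$ for $l>0$, and $\pi_l(s)\lesssim\beta T^{-1/2}e^{-\beta l}$ for $s\in[T/2,T]$. Splitting the second integral at $T/2$ yields
$$G_T(y,y')\lesssim(\beta/g)\,T^{-1/2}e^{-\beta y}\psi_p(y').$$
This extends to $\star$ because $G_T(\star,y')\lesssim G_{T+1}(0,y')$.

The conditional density of $X_T$ is $O(T^{-1/2})$, so (2.5) gives (i). For (ii), apply the kernel bound with $p=(1,T^{-1/2})$, for which $g\gtrsim\beta$. It gives $G_T\lesssim T^{-1/2}e^{\beta(y'-y)}$, and symmetry gives $G_T\lesssim T^{-1/2}$. ∎

## 3. Staying ahead of a barrier

**Lemma 2.** *Let $N$ have bounded jumps. Suppose that $N_s-\delta s$ is a local supermartingale, with $\delta\ge0$, whose predictable bracket grows at rate at least $c$. Then, for $N_0\ge 0$,*
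$$\mathbb P(N>0\text{ on }[0,T])\lesssim(1+N_0)(\delta+T^{-1/2}).$$

*Proof.* Let $\lambda=C(\delta+T^{-1/2})$ with $C$ large. We may assume $\lambda\le1$. By Itô's formula, $e^{-\lambda N_s-s/T}$ is a bounded submartingale up to the first time $\tau$ at which $N\le0$. So $e^{-\lambda(N_0+C)}\le1-(1-e^{-1})\mathbb P(\tau>T)$. ∎

We need finer estimates in three settings. Each has a height process $N$, a planar process $Q$, and a function $h$ on the quadrant, homogeneous of degree $a$. We extend $h$ by $0$ to $x\le0$ and write $\bar a=\min(a,1)$.

**(A)** $D\le2$, $\theta'=0$, $\psi=1$. Let $N_s=X_s\mp2s$ and $Q=(N,Y)$. Take
$$h=xy,\quad a=2\quad(D<2);\qquad\quad h=|z|^a\sin\big(a(\tfrac\pi2-\theta)\big),\quad a=1\mp b\quad(D=2).$$

**(B)** $D>2$, $\theta'\le\theta_c$, decaying tilt. Let
$$N_s=X_s\mp\Big(\Lambda's+\beta'Y_s-\frac{\beta'}{\nu+\beta}\mathbf 1_{Y_s=\star}\Big).$$
By (2.1) this is a martingale. Take $Q=(N,0)$, $h=x$, $a=1$, and put $\gamma=\Lambda'(\alpha)-w_*\asymp\theta'$. In the field $Y$ has drift $-2\beta\le-c$. So $Y$ is positive recurrent, and its excursion heights and return times to $\star$ have uniform exponential tails.

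In (A) and (B) we may add any constant to $N$.

**(C)** $\theta'>\theta_c$, growing tilt, forward process only. Write
$$e^{-\beta y}\psi_p=e^{-2\beta y}+\frac g{2\beta}(1-e^{-2\beta y}).$$
Replace $p$ by $(1+\lambda)p$ with $|\lambda|\le cg$. Since $2\beta ye^{-2\beta y}\le1-e^{-2\beta y}$, the logarithmic derivative of this expression in $\lambda$ is $O(1/g)$. The likelihood ratio of the growing tilts for $(1+\lambda)p$ and $p$ is therefore a martingale of the form
$$\exp\big(\lambda S(s,Z_s)-\lambda^2s+O(|\lambda|/g)\big).\tag{3.1}$$
Its derivative at $\lambda=0$, plus a constant, is a martingale $N$ with bounded jumps and $S\le N\le S+C/g$. Take $Q=(N,0)$, $h=x$, $a=1$.

In (A) and (B), $T_0\ge1$ is arbitrary. In (C), $T_0=Cg^{-2}$ with $C$ large. Fix any $A\ge1$ in (A), and let $A=1$ otherwise.

**Lemma 3.** *Start from any state, and let $T\ge T_0$. For $L<N_0$ put $z=Q_0-(L,0)$, and let $\tau$ be the first time that $N\le L$ or the process is killed.*

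1. *Ignoring killing, $\mathbb E\exp\big(2A\sup_{s\le T}|Q_s-Q_0|/\sqrt T\big)\lesssim1$.*
2. *$\mathbb E[h(Q_T-(L,0));\tau>T]\le h(z)+C(\sqrt T+|z|)^{a-\bar a}$. If $D\ge2$, the reverse inequality holds with $-C$ in place of $C$.*
3. *For all $K,\eta>0$ there is $\varepsilon>0$ such that $\mathbb P(\tau>T)\le\eta$ whenever $T\ge T_0/\varepsilon$, $|z|\le K\sqrt T$ and $h(z)\le\varepsilon T^{a/2}$.*

*Proof.* In (B) and (C), part 2 is optional stopping.

In (B), $\ell_T\le2\beta T+\sqrt2\sup_{[0,T]}|W|$, and $\exp(\lambda N_s-C\lambda^2(s+\ell_s))$ is a supermartingale for bounded $\lambda$. Taking $|\lambda|\asymp T^{-1/2}$ and using the maximal inequality gives part 1. Part 3 follows from Lemma 2.

In (C), part 1 follows from (3.1) with $\lambda=\pm4T^{-1/2}$ and the maximal inequality. Stopping (3.1) with $\lambda=-T^{-1/2}$ gives $1\le e^{C\sqrt\varepsilon}\,\mathbb Ee^{-(\tau\wedge T)/T}$, which implies part 3.

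Now consider (A). Both $\ell_T$ and $\sup|Y_s-Y_0|$ are $O(\sup_{[0,T]}|W|)$. The time spent on the road is at most a sum of $1+\mathrm{Poisson}(\nu\ell_T)$ independent exponential variables. This gives part 1.

For part 2, extend a harmonic function $\varphi$ to the road by $\varphi(x,\star)=(\varphi-\varphi_y/\nu)(x,0)$. Then $\varphi(Q_s)$ has no drift in the field and no $d\ell$ term. Its drift on the road, killing included, is
$$\big(D\partial_x^2\pm2(D-1)\partial_x-(2-D)\big)(\varphi-\varphi_y/\nu)+\frac\mu\nu\varphi_y .\tag{3.2}$$
If $D<2$, this is negative for $\varphi=(x+C_1)(y+C_1)$, $x\ge0$, with $C_1$ large.

If $D=2$, the choice of $a$ means that $\cot(a\pi/2)=\pm2\nu/\mu$. Equivalently, $\pm2h_x+\frac\mu\nu h_y=0$ on $y=0$. For
$$\varphi=h+K_1|z|^{a-1}\frac{\sin((a-1)\theta)}{a-1},$$
the drift (3.2) therefore equals $K_1\frac\mu\nu x^{a-2}+O(x^{a-2}+|K_1|x^{a-3})$. Take $|K_1|$ large and translate $\varphi$ by a large constant in $x$. The drift then has the sign of $K_1$ for all $x\ge0$.

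In every case $|\varphi-h|\lesssim(1+|z|)^{a-\bar a}$. Optional stopping and part 1 give part 2.

For part 3, first discard the event $|Q_T-Q_0|>K_2\sqrt T$ using part 1. Next discard the event $h(Q_T-(L,0))\le\varepsilon_1T^{a/2}$ using Lemma 1(ii). For $K_2$ large, and then $\varepsilon_1$ small, this costs at most $\eta/2$. By part 2, the remaining probability is at most $(\varepsilon+C_KT^{-\bar a/2})/\varepsilon_1$. ∎

We also use the elementary bound
$$|h(z+(L,0))-h(z)|\lesssim|L|^{\bar a}(|z|+|L|)^{a-\bar a}.\tag{3.3}$$
We call the times $2^iT_0$, $i\ge0$, *dyadic*.

**Lemma 4.** *Let $|Q_0|\lesssim\sqrt{T_0}$, and let $\zeta$ be a stopping time no later than the killing time. For dyadic $T\le T_1$, let $L_T\ge1$ and $\epsilon_T=(L_T/\sqrt T)^{\bar a}$. Assume that $\sum\epsilon_T\lesssim1$ and that*
$$\mathbb P\big(\zeta>2T,\ \inf_{[T,2T]}N\le-L_T\big)\ \text{ is negligible}.\tag{3.4}$$
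*Then, for $T_0\le T\le T_1$,*
$$M_T:=\mathbb E\big[e^{A|Q_T|/\sqrt T};\zeta>T\big]\lesssim(T_0/T)^{a/2}\,(M_{T_0}+1/T_0).$$

*Proof.* Put $m_T=T^{a/2}M_T$ and $h_T=\mathbb E[h(Q_T+(L_T,0));\zeta>T]\lesssim m_T$. By Lemma 3(1), $m_{T'}\lesssim m_T$ for $T\le T'\le2T$. So we need only treat dyadic $T$ with $T/T_0$ large.

By Cauchy–Schwarz, the event in (3.4) contributes negligibly to $m_{2T}$ and $h_{2T}$. Condition at time $T$. Lemma 3(2) and (3.3) give
$$h_{2T}\le h_T+C(\epsilon_T+\epsilon_{2T})m_T+\text{negligible}.$$

Next consider the conditional expectation of $e^{A|Q_{2T}|/\sqrt{2T}}$ on survival above $-L_T$ during $[T,2T]$. There are three cases.

- If $|Q_T|\ge K\sqrt T$, it is at most $Ce^{-K/4}e^{A|Q_T|/\sqrt T}$.
- If $|Q_T|<K\sqrt T$ and $h(Q_T+(L_T,0))\le\varepsilon T^{a/2}$, it is at most $C\sqrt\eta\,e^{A|Q_T|/\sqrt T}$, by Lemma 3(3) and Cauchy–Schwarz.
- Otherwise it is at most $C_{K,\varepsilon}T^{-a/2}h(Q_T+(L_T,0))$.

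Taking $K$ large and $\eta$ small, we get
$$m_{2T}\le\tfrac12m_T+C_1h_T+\text{negligible}.$$
So at each step $\max(m_T,2C_1h_T)$ grows by a factor at most $1+C(\epsilon_T+\epsilon_{2T})$, up to a negligible error. The product of these factors is bounded. ∎

**Lemma 5.** *For $T\ge1$, the measures (2.6) satisfy the following bounds.*

- *In (A), $\int e^{A|(x-2T,y)|/\sqrt T}dn_T\lesssim T^{-a/2}$, with the forward value of $a$.*
- *In (B), $|n_T|\lesssim\theta'+T^{-1/2}$.*
- *In (C), for $T\ge T_0$, $\ |n_T|\lesssim g^{-1}T^{-1/2}$. If $D=2$, then also $|n_T|\lesssim\theta'^{-b}T^{-1/2}$.*

*Proof.* Apply Lemma 4 to the forward process, with $\zeta$ its lifetime including killing by $V$. Take $T_0=1$ in (A) and (B). In (A) and (C) take $L_T=T^{1/8}$. In (B) take $L_T=T^{1/8}+2\gamma T$ and $T_1=\max(1,\gamma^{-2})$, and use monotonicity of the mass beyond $T_1$.

We check (3.4). Outside an event of negligible probability, the following hold on $[0,2T]$:

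- $|Z|\le T^2$;
- $Z$ oscillates by at most $T^{1/16}$ on unit time intervals;
- in (B), $Y\le T^{1/16}$.

Since $F\le1$, the density of $n_s$ is $O(e^N)$ in (A), $O(e^{\alpha(N+\gamma s+\beta'y)})$ in (B), and $O((1+y)e^S)$ in (C). So if $N\le-L_T$ at some time in $[T,2T]$, then at the preceding integer time the process was at a point where this density is at most $Ce^{-cT^{1/8}}$. Summing over integer times proves (3.4).

This gives all the claims except the last. For that one, $T_0\asymp\theta'^{-2}$. At time $T_0$, the measure of (C) has density
$$e^{(\alpha-1)x}\psi_p(y)\lesssim e^{C|(x-2T_0,y)|/\sqrt{T_0}}$$
with respect to the measure of (A). Also $|N|\lesssim|(x-2T_0,y)|+\sqrt{T_0}$. The bound for (A), with $A$ large, gives $M_{T_0}\lesssim\theta'^{1-b}$. Lemma 4 concludes. ∎

For the rest of this section we are in (B), or in (A) with $D=2$.

**Lemma 6.** *There are $\xi_*,\varepsilon>0$ with the following property. Start on the road with $N_0=\xi\ge\xi_*$, and let $T_0=\xi^2$. Attach to $T_0$ the block $[0,T_0]$, and to each later dyadic $T'$ the block $(T'/2,T']$. For dyadic $T$, let $\mathcal E_T$ be the event that, on the block of every dyadic $T'\le T$,*
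$$N>T'^{1/8},\qquad\text{and}\qquad Y\le T'\ \text{ in (A)},\quad Y\le T'^{1/16}\ \text{ in (B)}.$$
*Then*
$$\mathbb P\big(\mathcal E_T,\ N_T\ge\varepsilon\sqrt T,\ |Q_T|\le\sqrt T/\varepsilon\big)\gtrsim(\xi/\sqrt T)^a .$$

*Proof.* Apply Lemma 4 with $\zeta$ the first failure of these constraints and $L_T=1$. It gives $m_T=T^{a/2}M_T\lesssim\xi^a$.

Now let $h_T=\mathbb E[h(Q_T-(T^{1/8},0));\mathcal E_T]$. On each block, the constraint on $Y$ fails with negligible probability. So Lemma 3(2) and (3.3) give $h_{T_0}\ge c\xi^a$ for large $\xi_*$, and
$$h_{2T}\ge h_T-CT^{-3\bar a/8}m_T-\text{negligible}.$$
Summing over dyadic $T\ge\xi^2$ gives $h_T\ge c\xi^a/2$ for all $T$, if $\xi_*$ is large.

The set where $N_T<\varepsilon\sqrt T$ or $|Q_T|>\sqrt T/\varepsilon$ contributes $o(1)\,m_T$ to $h_T$ as $\varepsilon\to0$. On its complement, $h\le C_\varepsilon T^{a/2}$. ∎

**Lemma 7 (steering).** *Fix $0<\varepsilon<1<K$. Let $T$ be large and $T'\in[\varepsilon T,KT]$.*

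*In (A), let $N_0\ge\varepsilon\sqrt T$ and $|Q_0|\le K\sqrt T$. Restricted to paths with $N\ge\varepsilon\sqrt T/3$ and $Y\le3K\sqrt T$, the density of $Q_{T'}$ is $\gtrsim1/T$ on $[\varepsilon\sqrt T,K\sqrt T]^2$.*

*In (B), let $Y_0\le T^{1/16}$ and $|x'-X_0\mp\Lambda'T'|\le K\sqrt T$. Restricted to paths on which $X$ stays within $\varepsilon\sqrt T$ of the linear interpolation from $X_0$ to $x'$, the density of $Z_{T'}$ at $(x',\star)$ is $\gtrsim T^{-1/2}$.*

*Proof.* Let $\eta$ be small. The constants $c_0$ and $K_0$ below do not depend on $\eta$.

(A) The road time before $\eta T$ is $O(\sqrt{\eta T})$ in probability. Reflected Brownian motion stays above $\sqrt{\eta T}$ during $[\eta T/2,\eta T]$ with probability bounded below. So $\mathbb P(Y_{\eta T}\ge\sqrt{\eta T})\ge c_0$.

By Lemma 3(1), for small $\eta$ we may also require that $Q$ moves by less than $\varepsilon\sqrt T/2$, at the cost of halving $c_0$. Afterwards keep only paths that avoid the road. On these $Q$ is a planar Brownian motion, and the claim follows by scaling.

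(B) With probability tending to $1$, $Y$ reaches $\star$ before time $\eta T$. By reversibility, $\mathbb P_\star(Y_s=\star)$ is at least the stationary mass of $\star$ for every $s$. Moreover
$$|\alpha q_s-\Lambda's|\lesssim|N_s-N_0|+|B(q_s)|+Y_0+Y_s+1 .$$
So, with probability at least $c_0$, both $Y_{\eta T}=\star$ and $\sup_{s\le\eta T}|\alpha q_s-\Lambda's|\le K_0\sqrt{\eta T}$.

Given such a path $Y$, the process $X$ is Gaussian. Its endpoint has density $\gtrsim(\eta T)^{-1/2}$ within $3\sqrt{\eta T}$ of $X_0\pm\Lambda'\eta T$. With probability at least $1/2$, the corresponding bridge stays within $O(\sqrt{\eta T})$ of its chord.

Choose $\eta$ small with $T'/(\eta T)$ an integer. Chain these steps through windows of length $\sqrt{\eta T}$ along the segment from $X_0$ to $x'$. ∎

## 4. The upper bound

Use the decaying tilt with $\theta'=\theta$. By (2.5), $u\lesssim1$, that is, $F\lesssim e^{-H(\|z\|-t)}$. This proves (1.3) when $\|z\|-t\ge d(z)$. So we may assume that $r$ is large and $|t-\|z\||\lesssim\log r$.

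Fix $C_0$ large. Use the decaying tilt with
$$\theta'=\begin{cases}0,&\theta\le C_0r^{-1/2},\\ \theta_c,&\theta_c\le\theta\le\theta_c+C_0r^{-1/2},\\ \theta,&\text{otherwise.}\end{cases}$$
By (2.4), $\xi:=S(t,z)-\log P(z)=H(\mathcal T(z)-t)+O(1)$. We may assume $\xi\ge1$.

Let $T=t/4$. Let $\tau$ be the first time that the backward process is killed or satisfies $S(t-s,Z_s)\le\log P(z)$. Since $u\le e^S$, (2.5) gives
$$u(t,z)\le P(z)+I,\qquad I=\mathbb E_z[u(3T,Z_T);\tau>T].$$
It suffices to prove $I\lesssim\xi^2P(z)$, because then $F\lesssim\xi^2e^{-\xi}$.

For every $\theta'$ we have
$$\mathbb P_z(\tau>T)\lesssim\xi\,(1-|p|^2+T^{-1/2}).\tag{4.1}$$
To see this, consider
$$S(t-s,Z_s)-\log P(z)+1-\frac\beta{\nu+\beta}\mathbf 1_{Y_s=\star}.$$
At the killing time, let this process jump by $-1$ and continue as a Brownian motion. The $d\ell$ terms in its drift cancel. Its drift is $1-|p|^2$ in the field, and on the road it is
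$$H-2D\alpha^2+\frac{\mu\nu\beta}{(\nu+\beta)^2}-k\le0 .$$
Its bracket grows at rate at least $2|p|^2$ in the field and $2D\alpha^2+k\ge1$ on the road. Lemma 2 gives (4.1).

**Case 1: $\theta'>\theta_c$.** Here $|p|=1$, and $T\ge T_0$ because $C_0$ is large. Lemma 1(i), Lemma 5 and (4.1) give
$$I\lesssim\beta g^{-2}T^{-2}\quad(D\ne2),\qquad I\lesssim\theta^{-b}T^{-2}\quad(D=2).$$
Both bounds are $\asymp P(z)$.

**Case 2: $D\le2$, $\theta'=0$.** Let $a$ and $\hat a$ be the backward and forward exponents in (A). Lemmas 1(ii) and 5 give $\sup u(3T,\cdot)\lesssim T^{-1-\hat a/2}$.

Normalise $N_0=\xi$. Lemma 4, with $\zeta=\tau$, $L_T=1$ and $T_0=\xi^2+y^2$, gives
$$\mathbb P(\tau>T)\lesssim\big((\xi+y)/\sqrt T\big)^a.$$

If $y>\xi$, first run the planar Brownian motion $Q$ until it leaves $(0,2y)\times(y/2,3y/2)$. The mean exit time is at most $\xi y$, and the probability of leaving with $N>0$ is $O(\xi/y)$. Since $y\lesssim\sqrt T$ and $a\le2$,
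$$\mathbb P(\tau>T)\lesssim\frac{\xi y}T+\frac\xi y\Big(\frac y{\sqrt T}\Big)^a\lesssim\xi y^{a-1}T^{-a/2}.$$
In either case $I\lesssim\xi^2(1+y)^{a-1}T^{-1-(a+\hat a)/2}\asymp\xi^2P(z)$.

**Case 3: $D>2$, $\theta'\le\theta_c$.** Let $\bar u(s,y)=\int u(s,x,y)\,dx$. By (2.5), $\bar u(t-s,Y_s)$ is a bounded submartingale. The conditional Gaussian bound gives
$$I\lesssim T^{-1/2}\,\mathbb E[\bar u(2T,Y_{2T});\tau>T].$$
Since $\star$ is an atom, $\bar u(s,\star)\lesssim|n_s|\lesssim\theta'+s^{-1/2}$.

If $\theta'$ is below a small constant, $Y$ visits $\star$ during $[2T,3T]$ except with negligible probability, and we stop there. Otherwise we use $\bar u\lesssim1\lesssim\theta'$. Thus
$$I\lesssim T^{-1/2}(\theta'+T^{-1/2})\,\mathbb P(\tau>T)+\text{negligible}.$$

If $\theta'>0$, apply (4.1), with $1-|p|^2\asymp\theta_c-\theta'$.

If $\theta'=0$, use $\alpha\beta'>\beta$. It allows us to normalise the backward martingale in (B) so that $\alpha N_s\ge S(t-s,Z_s)-\log P(z)$ and $N_0\lesssim\xi+y$. Lemma 2 then gives $\mathbb P(\tau>T)\lesssim(\xi+y)T^{-1/2}$.

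In both cases $I\lesssim\xi P(z)$. This proves (1.3). ∎

## 5. Lower bounds on the road

Let $D\ge2$. Put $\rho(t)=w_*t-\frac3{2\alpha_*}\log t$ if $D>2$, and $\rho(t)=2t-2\log t$ if $D=2$. By (1.3), (2.2) with $\theta'=0$, and (2.3), we have for $t\ge1$
$$V(t,x,y)\lesssim e^{-c(x-\rho(t))}\times\begin{cases}1,&D>2,\\(2+y)^C,&D=2.\end{cases}\tag{5.1}$$

**Proposition 8.** *There is $\xi_0$ such that the following holds for each $K$, all large $t$, and $\xi:=x-\rho(t)\ge\xi_0$.*

*(a) If $D=2$ and $\xi\le K\sqrt t$, then $e^{x-2t}v(t,x,0)\gtrsim\xi^{1+b}t^{-2}$.*

*(b) If $D>2$, $\alpha\in[\alpha_*,\alpha_c]$ and $|x-\Lambda'(\alpha)t|\le K\sqrt t$, then $e^{\alpha x-\Lambda(\alpha)t}v(t,x,0)\gtrsim\xi t^{-3/2}$.*

*Proof.* By (2.7) it suffices to prove the same bounds for $u(t,x,\star)$. We exhibit sets of paths on which $\int V=O(1)$ by (5.1). Absorption then costs only a constant factor.

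**Step 1: points at distance $\gtrsim\sqrt t$ ahead of the front.** Start the forward process at time $1$ from $[0,1]\times\{\star\}$, which has $n_1$-mass $\gtrsim1$. Normalise $N_0=\xi_*$.

Let $D=2$. Use Lemma 6 up to a dyadic time in $(t/8,t/4]$, and then Lemma 7. For any fixed $\varepsilon$ and $K$ this gives
$$u(t,x,y)\gtrsim t^{-(1-b)/2-1}\qquad\text{if }\ x-2t,\ y\in[\varepsilon\sqrt t,K\sqrt t].\tag{5.2}$$

Let $D>2$. Then $X_s-w_*s\ge N_s+\gamma s-C$. Let $T_1$ be the largest dyadic time not exceeding $\min(t/4,K_1\gamma^{-2})$, with $K_1$ large. The event of Lemma 6 at time $T_1$ has probability $\gtrsim\gamma+t^{-1/2}$.

If $T_1\le t/8$, then $\gamma^2T_1\ge K_1/2$, and we continue until time $t/4$. By Doob's inequality on dyadic blocks, $N_s\ge-\gamma s/2$ for all $s\ge T_1$, except with conditional probability $O(1/K_1)$. On this event $X_s-w_*s\ge\sqrt s-C$. At a further small cost we may require $|N_{t/4}|\lesssim\sqrt t$ and $Y_{t/4}\le t^{1/16}$.

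In both cases we reach a time $s\asymp t$ at which
$$X_s-w_*s\gtrsim\sqrt t,\qquad |X_s-\Lambda's|\lesssim\sqrt t,\qquad Y_s\le t^{1/16}.$$
Lemma 7, with a sufficiently narrow tube, gives
$$u(t,x,\star)\gtrsim(\gamma+t^{-1/2})\,t^{-1/2}\qquad\text{if }\ x-w_*t\ge\varepsilon\sqrt t,\quad |x-\Lambda't|\le K\sqrt t.\tag{5.3}$$
Since $\xi\lesssim\gamma t+\sqrt t$, this proves (b) when $\xi^2\ge t/4$.

**Step 2: approaching the front.** In (b) we may now assume $\xi^2<t/4$. Then $\alpha-\alpha_*=O(t^{-1/2})$, and replacing $\alpha$ by $\alpha_*$ changes $\alpha x-\Lambda t$ by $O(1)$. So take $\alpha=\alpha_*$.

Run the backward process from $(x,\star)$ with $N_0=\xi$. For $s\le t/2$, the quantity $X_s-\rho(t-s)$ equals $N_s+O(1)$ in (A), and $N_s-\beta'Y_s+O(1)$ in (B).

Use Lemma 6 up to a dyadic time in $(t/8,t/4]$, omitting this stage in (a) if $\xi^2\ge t/4$. Then use Lemma 7 for a time $t/4$ to enter the region of (5.2) or (5.3), with conditional probability $\gtrsim1$. Formula (2.5) gives
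$$u(t,x,\star)\gtrsim(\xi/\sqrt t)^{1+b}\,t^{-(1-b)/2-1}\quad\text{in (a)},\qquad u(t,x,\star)\gtrsim(\xi/\sqrt t)\,t^{-1}\quad\text{in (b)}.\qquad∎$$

## 6. Lower bounds in the field

In this section $t=\mathcal T(z)$, $y\ge y_0$ for a large constant $y_0$, and $r$ is large. We prove
$$v(\mathcal T(z),z)\gtrsim1.\tag{6.1}$$
We always choose $|\theta'-\theta|\lesssim r^{-1/2}$. By (2.4), $j(t,z)=O(1)$, and (6.1) is equivalent to $(e^Sv)(t,z)\gtrsim P(z)$.

**Lemma 9.** *Let $\Delta_0\ge1$ and $1\le J\lesssim\Delta_0$. Let $\Sigma$ be a set of pairs $(s,x')$ with $s\ge0$ such that, writing $z'=(x',0)$ and $\Delta=t-s$,*
$$\Delta\asymp\Delta_0,\qquad|z-z'-2p\Delta|\lesssim\sqrt{\Delta_0},\qquad j(s,z')\ge cJ-C.$$
*Then*
$$(e^Sv)(t,z)\gtrsim\frac{yJ}{\Delta_0^3}\,\mathcal I,\qquad \mathcal I=\iint_\Sigma(e^Sv)(s,z')\,ds\,dx'.$$

*Proof.* Apply the Feynman–Kac formula in the half-plane, stopped at the road. It gives
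$$(e^Sv)(t,z)\ge\iint_\Sigma(e^Sv)(s,z')\,\frac y{4\pi\Delta^2}\,e^{-|z-z'-2p\Delta|^2/4\Delta}\;\mathbb E\big[e^{-\int V}\big]\,ds\,dx'.$$
In the expectation, the path $Z$ joins $(s,z')$ to $(t,z)$. Its first coordinate is a Brownian bridge, and its second is an independent three-dimensional Bessel bridge from $0$ to $y$. We must show $\mathbb E[e^{-\int V}]\gtrsim J/\Delta$.

Write $Z=(X,|\mathbf W|)$, where $(X,\mathbf W)\in\mathbb R^4$ is the segment from $(x',0,0,0)$ to $(x,y,0,0)$ plus a centred Brownian bridge $\mathbf B$. Let $B^1$ be the component of $\mathbf B$ along $(\alpha,\beta,0,0)$, and let $B^\perp$ be the orthogonal part. For $s'\in[s,t]$ put $\bar s=\min(s'-s,t-s')$.

Let $R$ be $(|p|/H)B^1$ plus the affine function going from $1+cJ$ to $1$. By $|\mathbf W|\ge\mathbf W_1$ and (2.3),
$$\mathcal T(Z_{s'})-s'\ge j(s',Z_{s'})\ge R_{s'}-C\log(2+\bar s+|\mathbf B_{s'}|).$$

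Consider the three events that, for all $s'$,
$$R_{s'}\ge\bar s^{1/4}-C_1,\qquad B^1_{s'}\ge-C_1(1+\bar s),\qquad|B^\perp_{s'}|\le C_1(1+\bar s).$$
On their intersection $|\mathbf B|\lesssim1+\bar s+|R|$, so $\mathcal T(Z_{s'})-s'\ge\frac12\bar s^{1/4}-C$. Then (1.3) gives $\int V=O(1)$.

By reflection, $\mathbb P(R>0)\asymp J/\Delta$. Conditioned on this event, $R$ is a multiple of a three-dimensional Bessel bridge. That bridge stochastically dominates the modulus of a centred Brownian bridge in $\mathbb R^3$.

By the Dvoretzky–Erdős test, Brownian motion in $\mathbb R^3$ eventually stays outside the ball of radius $s^{1/3}$ at time $s$. Apply this to each half of the bridge, through the usual time change. It shows that the first event has probability $\gtrsim J/\Delta$ for large $C_1$, uniformly in $\Delta$.

The other two events have probability at least $1/2$ for large $C_1$. The first two are positively correlated by Slepian's inequality, since the bridge has nonnegative covariances. The third is independent of them. ∎

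Fix $C_0$ large and $\theta_1$ small. The following cases cover all directions.

**1. $D<2$, or $\theta\ge\theta_c+\theta_1$.** Take $\theta'=\theta$, $\Sigma=[1,2]\times[0,1]$, $\Delta_0=r$ and $J=1$. Since $z-2pt=O(\log r)$, Lemma 9 gives the lower bound $yr^{-3}\asymp P$.

**2. $D=2$ and $\theta\le C_0r^{-1/2}$.** Take $\theta'=0$, $J=y$ and $\Delta_0=\eta y^2$, with $\eta$ so small that $\Delta_0\le t/4$. Define $\Sigma$ by
$$\Delta\in[\Delta_0,2\Delta_0],\qquad x'-x+2\Delta\in[y,2y].$$
Since $x=\rho(t)+O(\log y)$, both $x'-\rho(s)$ and $j(s,z')$ are $\asymp y$. Proposition 8(a) gives $\mathcal I\gtrsim y^3\cdot y^{1+b}r^{-2}$. The lower bound is $y^br^{-2}\asymp P$.

**3. $D=2$ and $C_0r^{-1/2}\le\theta\le\theta_1$.** Take $\theta'=\theta$, $J=1/\theta$ and $\Delta_0=r$. Define $\Sigma$ by
$$s\in[\theta^{-2},2\theta^{-2}],\qquad x'-2s\in[\sqrt s,2\sqrt s].$$
There $S(s,z')=x'-2s+O(1)\asymp J$ and $|z'-2ps|\lesssim1/\theta\lesssim\sqrt r$. Proposition 8(a) gives $\mathcal I\gtrsim\theta^{-3}\cdot\theta^{3-b}$. The lower bound is $\theta^{-b}r^{-2}\asymp P$.

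**4. $D>2$ and $\theta_c-C_0r^{-1/2}\le\theta\le\theta_c+\theta_1$.** Take $\theta'=\max(\theta,\theta_c)$, $J=\min\{(\theta'-\theta_c)^{-1},\sqrt r\}$ and $\Delta_0=r$. Define $\Sigma$ by
$$s\in[J,2J],\qquad|x'-\Lambda'(\alpha_c)s|\le\sqrt s.$$
There $S(s,z')=\alpha_cx'-2s+O(1)\asymp J$ and $x'-\rho(s)\asymp s$. Proposition 8(b) gives $\mathcal I\gtrsim J$. The lower bound is $J^2r^{-2}\asymp P$.

**5. $D>2$ and $\theta\le\theta_c-C_0r^{-1/2}$.** Take $\theta'=\theta$ and $\Delta_0=(1-\sigma)\|z\|=y/(2\beta)$. Restrict to $|\Delta-\Delta_0|\le\sqrt{\Delta_0}$. By (1.2), and since $C_0$ is large,
$$s\asymp\sigma r,\qquad x-2\alpha\Delta=\Lambda's+O(\sqrt{\Delta_0}+\log r).$$

If $\sigma\ge1/2$, take $J=y$ and $|x'-(x-2\alpha\Delta)|\le\sqrt{\Delta_0}$. Then
$$S(s,z')=S(t,z)+(1-|p|^2)\Delta+O(\sqrt y).$$
So $j(s,z')\asymp y$ by (2.3), and hence $x'-\rho(s)=w_*(\mathcal T(z')-s)+O(1)\gtrsim y$. Proposition 8(b) gives $\mathcal I\gtrsim y\cdot yr^{-3/2}$. The lower bound is $yr^{-3/2}\asymp P$.

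If $\sigma<1/2$, then $\Delta_0\asymp y\asymp r$. Take $J=\sigma r$ and $|x'-\Lambda's|\le\sqrt s$. Since $\alpha-\alpha_*\gtrsim1$, both $S(s,z')$ and $x'-\rho(s)$ are $\asymp s$. Proposition 8(b) gives $\mathcal I\gtrsim\sqrt r$. The lower bound is $\sigma r^{-1/2}\asymp P$.

This proves (6.1).

## 7. End of the proofs

**Proof of the Theorem.** Estimate (1.3) was proved in §4.

By (6.1), interior gradient estimates, (2.3) and (2.7), there is $C_1$ such that $F(\mathcal T(z)+C_1,z)\gtrsim1$ for all large $|z|$, the road included. Fix $t_0$ large. The set $\{\mathcal T+C_1\le t_0\}$ is bounded, and $F(t_0,\cdot)$ is bounded below on it. Stop the supermartingale $F(t-s,Z^0_s)$ when it leaves the region $\{t\ge t_0,\ t\ge\mathcal T(z)+C_1\}$. This shows that $F\gtrsim1$ in that region.

Hence $l=\liminf_{t-\mathcal T(z)\to\infty}F(t,z)$ is positive. Take a sequence $(t,z)$ that realises $l$, and use
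$$F(t,z)=\mathbb E_zF(t-1,Z_1^0)+\mathbb E_z\int_0^1\mathbf 1_{Y^0_s\ne\star}\,f\big(F(t-s,Z^0_s)\big)\,ds.$$
For each $s\le1$, the variable $F(t-s,Z_s^0)$ is at least $l-o(1)$ in probability and has mean at most $l+o(1)$. So it converges to $l$ in probability.

The expected time spent in the field during $[0,1]$ is bounded below. The identity therefore gives $l\ge l+cf(l)$, which forces $l=1$. ∎

**Proof of the Corollary.** For fixed $\theta$ we have $P\asymp r^{-\kappa}$, which gives (i).

If $D\le2$, the level set satisfies $|z|=2t+\log P(z)+O(1)$, and $|z|-x\asymp y^2/t$. So $x$ is within $O(1)$ of its maximum exactly when $y\asymp\sqrt t$. There $P\asymp t^{-5/2}$ if $D<2$, and $P\asymp t^{-2+b/2}$ if $D=2$.

If $D>2$, then (2.2) and (2.3) give $x\le\rho(t)-cy+C$ on $\{v\ge m\}$. The value $\rho(t)+O(1)$ is attained at $y=0$. This proves (ii). ∎
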